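\documentclass[a4paper,11pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\def\R{\mathbf R}\def\Z{\mathbf Z}\def\T{\mathbf T}
\def\E{\mathbf E}\def\P{\mathbf P}\def\Ind{\mathbf 1}
\def\ep{\varepsilon}\def\dd{\mathrm d}
\def\cD{\mathcal D}\def\cA{\mathcal A}\def\cZ{\mathcal Z}
\def\cV{\mathcal V}\def\cL{\mathcal L}\def\cN{\mathcal N}
\def\cU{\mathcal U}\def\cF{\mathcal F}\def\bz{\mathbf z}
\def\la{\langle}\def\ra{\rangle}
\DeclareMathOperator{\dis}{dist}

\title{Branching Brownian motion with selection in a spatially extended population: Speed and genealogy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{quote}\small
\noindent{\bfseries Abstract.} We study the Brunet--Derrida model in a population spread over a $d$-dimensional lattice. Particles perform branching Brownian motion, children are sent to neighbouring sites, and every site keeps its $N$ right-most particles. We determine the speed on $\Z^d$ up to $O(\log^{-3}N)$: the length $\log N+3\log\log N$ of the well-mixed theory is replaced by $\log N+(3+3d/2)\log\log N$. On a torus with side of order $\log^{3/2}N$, we prove that the genealogy converges on the timescale $\log^3N$ to a spatial coalescent. Its lineages are directed polymers in a common Cauchy environment, and they merge at the atoms which they share.

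\medskip
\noindent{\bfseries Keywords.} Branching Brownian motion, noisy pulled front, coalescent, directed polymer.
\end{quote}

\section{Introduction}

Consider a population living on a graph $G$, which is either $\Z^d$ or the torus $\T_M^d=(\Z/M\Z)^d$, with $d\ge1$. Each particle has a \emph{site} $y\in G$ and a \emph{position} (or fitness) $x\in\R$. The positions follow independent standard Brownian motions. At rate 1, a particle produces a child, which has the same position and is sent to a uniformly chosen neighbouring site. A site has room for $N$ particles: whenever it holds $N+1$, its left-most particle is removed. We call this process the \emph{$N$-BBM on $G$}. With a single site it is the usual $N$-particle branching Brownian motion. On $\Z^d$ it is a noisy pulled front in $1+d$ dimensions.

For a single site, Brunet, Derrida, Mueller and Munier \cite{BD,BDMM1,BDMM2} predicted that the speed is governed by the length $\log N+3\log\log N$, and that the genealogy on the timescale $\log^3N$ is the Bolthausen--Sznitman coalescent \cite{BS}. They pointed out that the same trees describe directed polymers in mean field. Most fronts and populations of interest also extend in transverse directions, and one would like to know what becomes of these laws there. We \emph{determine the speed and the genealogy in every transverse dimension.
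\begin{enumerate}
\item On $\Z^d$, the asymptotic speed of the right-most particle is
\begin{equation}\label{eq:speed}
v_N=\sqrt2-\frac{\pi^2}{\sqrt2\,\big(\log N+(3+\frac{3d}2)\log\log N\big)^2}+O\Big(\frac1{\log^3N}\Big).
\end{equation}
On $\T_M^d$ with $M=O(\log^{3/2}N)$, the term $\frac{3d}2\log\log N$ is replaced by $d\log M$.
\item On $\T_M^d$ with $M$ of order $\log^{3/2}N$, the ancestral lineages of a uniform sample converge on the timescale $\log^3N$. In the limit they are directed polymers in a Poisson environment of intensity $\dd t\,\dd y\,\rho^{-2}\dd\rho$. Given the environment they move independently, except that lineages which visit the same atom merge.
\end{enumerate}}
The precise statements are Theorems \ref{th:speed} and \ref{th:gen}. The first one holds in infinite volume and over an infinite time horizon, but does not identify the constant in the error term. The second one is proved on bounded intervals of rescaled time, for a metastable initial condition.

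\subsection{Related work}

The correction of order $\log^{-2}N$ to the speed was proved by B\'erard and Gou\'er\'e \cite{BG} for branching random walks with selection, and by Mueller, Mytnik and Quastel \cite{MMQ} for the one-dimensional noisy FKPP equation. Berestycki, Berestycki and Schweinsberg \cite{BBS} obtained the Bolthausen--Sznitman coalescent for branching Brownian motion with absorption. Maillard proved that the front converges to a L\'evy process, first for an approximate model with a moving barrier \cite{M1}, which is our starting point, and then for the $N$-BBM \cite{M2}. Our initial condition is modelled on that of \cite{M2}, where the behaviour beyond the timescale $\log^3N$ and the genealogy are listed as open questions. Berestycki and Tough \cite{BT} identified the stationary profile. All these works concern a well-mixed population. So does \cite{BZ}, where the particles move in $\R^d$ but selection is global.

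Pulled fronts with transverse directions have been debated in physics, see for example \cite{TRCS,Moro}. Genealogical trees and polymer trees in finite dimension are compared in \cite{BDS}. We know of no published proof of a second-order speed correction or of a limiting genealogy for such fronts. The environment in our limit is that of the continuum polymer in L\'evy noise of Berger and Lacoin \cite{BL}. Its partition function solves a stochastic heat equation studied in \cite{SLB,BCL}.

Several of our tools have earlier sources. The sine-weighted sums over particles come from \cite{BBS,M1}, and the monotone coupling from \cite{BG,M2}. Testing a noisy front against a survival probability is an idea found in \cite{Hal}. The Lyapunov function of Section \ref{sec:upper} is a version of the fractional moment method for polymers \cite{CV}. Uniqueness through a sequence of approximate duals goes back to Mytnik \cite{Myt}.

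\subsection{Heuristic ideas and overview of the results}

The picture behind the results is the following.
\begin{enumerate}
\item A front of width $\ell$ moves at speed about $\sqrt{2-\pi^2/\ell^2}$. It is driven by \emph{breakouts}, that is, particles which get a distance $\ell$ ahead of the bulk. A group of $V$ sites produces them at a rate of order $NVe^{-\sqrt2\ell}$.
\item Breakouts must occur on the timescale $\ell^3$ \cite{BDMM1}. During this time a lineage explores $V\approx\ell^{3d/2}$ sites. Hence $e^{\sqrt2\ell}\approx N\ell^{3+3d/2}$, which gives \eqref{eq:speed}.
\item Let $\cZ(t,y)$ be the exponential of $\sqrt2$ times the local position of the front. It evolves by the heat flow, and a breakout adds a mass $\rho\cZ(t,y)$ at $y$, at rate $\rho^{-2}\dd\rho$. This mass descends from one particle, so all lineages which are traced back to it merge.
\end{enumerate}
If the torus is replaced by a point, each lineage joins an atom with probability $\rho/(1+\rho)$. This is the Poisson construction of the Bolthausen--Sznitman coalescent.

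The proofs do not isolate individual breakouts. Section \ref{sec:ceiling} bounds the left-most particle of a site by a supermartingale, using moments of order $1+1/d$, since second moments are too large when $d\ge2$. Section \ref{sec:speed} deduces the speed. In Section \ref{sec:local}, a sharp one-sided bound and a conservation law locate the places where selection acts. Section \ref{sec:gen} derives a martingale problem for neutral colours and solves it by duality.

\section{Brownian motion in an interval}

Throughout, $\ell$ is large, and
\[
\omega=\pi/\ell,\qquad \mu=\sqrt{2-\omega^2},\qquad \cD=\tfrac12\partial_x^2-\mu\partial_x+1,
\]
so that $\cD(e^{\mu x}f)=\frac12e^{\mu x}(f''+\omega^2f)$. Let $(b,c)$ be an interval of length $L$, and put $\dis(x)=(x-b)\wedge(c-x)$. Let $k_t(x,x')$ be $e^{\omega^2t/2}$ times the transition density of Brownian motion killed outside $(b,c)$. With $H_b,H_c$ denoting hitting times, set
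\[
\beta_t(x)=E_x\big[e^{\omega^2H_b/2};\ H_b\le t\wedge H_c\big].
\]

\begin{lemma}\label{lem:bm}
Suppose that $|L-\ell|\le K$ and $t\le K\ell^3$. The following hold with constants depending only on $K$.
\begin{enumerate}
\item[(a)] If $t\ge\ell^2$, then $k_t(x,x')=\frac2L\sin\frac{\pi(x-b)}L\sin\frac{\pi(x'-b)}L\,\big(1+O(t\ell^{-3}+e^{-t/\ell^2})\big)$.
\item[(b)] If $t\ge\ell^2$ or $|x-x'|\ge\ell/10$, then $k_t(x,x')\le C\dis(x)\dis(x')\ell^{-3}$ and $|\partial_xk_t(x,x')|\le C\dis(x')\ell^{-3}$.
\item[(c)] $k_t(x,x')\le C(x-b)(x'-b)(t^{-3/2}+\ell^{-3})$ and $\int_0^{K\ell^3}k_s(x,x')\dd s\le C(c-x)(1+c-x')$.
\item[(d)] Let $\chi\ge0$ be smooth with compact support in $(b,c)$. Then $\|k_t\chi\|_\infty\le C\|\chi\|_\infty$ and $\|(k_t\chi)'\|_\infty\le C\|\chi'\|_\infty$. If $x_1\ge(b+c)/2$ and $\chi=0$ on $[x_1,c]$, then $k_t\chi$ is non-increasing on $[x_1,c]$.
\item[(e)] $\beta_t(x)\le e^{Ct/\ell^3}\big(\frac{c-x}L+C\dis(x)(\ell^{-1}+t\ell^{-3})\big)$.
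\end{enumerate}
\end{lemma}

\begin{proof}
Since $\omega^2-\pi^2/L^2=O(\ell^{-3})$, scaling reduces the lemma to $(b,c)=(0,1)$ and $\omega=\pi$. For $t$ bounded away from $0$, the estimates in (a)--(d) follow from the sine series of the kernel. For bounded $t$, the method of images gives the bounds in (d). It also shows that off the diagonal the kernel is smooth up to $t=0$ and vanishes on the boundary, which gives (b). For (c), compare with the kernel and the Green function of a half-line.

The monotonicity follows from the maximum principle for $k_t\chi(2x_2-x)-k_t\chi(x)$ on $(x_2,c)$, for every $x_2\ge x_1$. Finally, $(1-x)\cos\pi x+(1+\pi t)\sin\pi x$ solves $\partial_tf=\frac12(f''+\pi^2f)$, has boundary values $1$ and $0$, and is non-negative at $t=0$. It therefore dominates $\beta_t$.
\end{proof}

\section{Preliminaries on the particle system}

\subsection{Notation}

If $G=\T_M^d$, we assume $M\le C_0\log^{3/2}N$ and set $V=M^d$. If $G=\Z^d$, we set $V=\lfloor\log^{3/2}N\rfloor^d$. We define $\ell$ by
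\begin{equation}\label{eq:ell}
e^{\sqrt2\ell}=NV\log^3N,\qquad\text{so that}\qquad e^{\mu\ell}\asymp NV\ell^3,
\end{equation}
and we put $\theta=1/d$ and $p=1+\theta/2$. The number $N$ is large, constants do not depend on it, and $o(1)$ refers to $N\to\infty$. \emph{From now on, positions are measured in the frame moving at speed $\mu$}, and $\xi$ stands for $x-\ell$.

Let $q$ be the transition kernel of the simple random walk on $G$. Put $\cA=q-I$ and $P_t=e^{t\cA}$. On the torus we have $VP_t(y,y')\le C(1+M/\sqrt t)^d$, hence
\begin{equation}\label{eq:P}
(VP_t(y,y'))^\theta\le C(\ell^3/t)^{1/2}\qquad\text{for }t=O(\ell^3).
\end{equation}

Write $\eta_t=\sum_i\delta_{(x_i,y_i)}$ for the configuration and $(\cF_t)$ for its filtration. Let $R_t$ be the largest position. We fill each site up to $N$ particles with dummies at $-\infty$, where all test functions vanish. Let $m_t(y)$ be the smallest position at site $y$, and let $NU_t(x,y)$ be the number of particles at $y$ to the right of $x$.

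Births into a given site occur at total rate $N$. Let $\hat m_t(y)$ be the position of the particle which would be removed by a birth into $y$ at time $t$. It equals $x_i\wedge m_t(y)$, where the parent $i$ is chosen with probability $q(y_i,y)/N$. Integrals and expectations involving $\hat m$ include an average over this choice. For a test function $g$, It\^o's formula gives
\begin{equation}\label{eq:ito}
\dd\la\eta_t,g\ra=\la\eta_t,(\cD+\cA)g\ra\dd t+\dd\mathcal M_t-\dd\mathcal K_t,\qquad
\dd\la\mathcal M\ra_t=\la\eta_t,(\partial_xg)^2+q(g^2)\ra\dd t.
\end{equation}
Here $\mathcal M$ is a martingale and $\mathcal K$ is the sum of $g$ over the removed particles. The compensator of $\mathcal K$ is $N\sum_yg(\hat m_t(y),y)\dd t$.

\subsection{Monotonicity}

A configuration \emph{dominates} another one if, for all $x$ and $y$, it has at least as many particles at $y$ to the right of $x$.

\begin{lemma}\label{lem:mono}
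Two finite $N$-BBMs on $G$ can be coupled so that an initial domination persists. This remains true if further particles are removed from the smaller system. It also remains true if $G$ is a torus and the larger system is the projection of an $N$-BBM on $\Z^d$.
\end{lemma}

\begin{proof}
At each site, pair the $k$-th right-most particle of the smaller system with the $k$-th right-most particle of the larger one. Give paired particles the same increments and the same births, and renew the pairing after each birth. A particle removed from the larger system has $N$ others to its right at its site. Its removal therefore does not change the $N$ largest positions there.
\end{proof}

Start from one particle. By Lemma \ref{lem:mono}, restarting from the right-most particle alone shows that $R$ is superadditive, with independent stationary blocks. Moreover, $R$ lies between a Brownian motion with drift $-\mu$ and the maximum of the system without selection. By Liggett's subadditive ergodic theorem \cite{Lig}, $\mu+R_t/t$ converges almost surely and in $L^1$ to a constant $v_N(G)$, the \emph{speed}.

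\section{The system below a ceiling}\label{sec:ceiling}

In this section $G$ is a torus. Fix $A\ge0$ and put $c=\ell+A$. In the \emph{truncated system}, particles are also removed when they hit $c$. It agrees with the $N$-BBM up to the first time $\tau_A$ at which this happens. Times are $O(\ell^3)$, and constants may depend on $A$ and on the time horizon. Put
\[
Y_t=\ell^{-3}+\sum_ie^{\mu\xi_i},\qquad Q_t(y)=\sum_{i:\,y_i=y}e^{p\mu\xi_i},\qquad Q_t=\sum_yQ_t(y).
\]

\subsection{A supermartingale}

Fix a time $t$, a site $y_0$, a level $b$ with $|b|\le K$, and $x_0\in[b,c-1]$. Let $\chi\le K$ be a smooth probability density supported in $(x_0,x_0+1)$. Using the kernel of $(b,c)$, define for $r\le t$
\[
g_s(x,y)=\frac{P_s(y,y_0)}N\int_b^{x\vee b}e^{\mu x'}k_s\chi(x')\dd x',\qquad
X_r=\la\eta_r,g_{t-r}\ra+e^{\mu b}\!\int\chi\,\beta_{t-r}.
\]
Then $X_t=\int\chi(x)e^{\mu x}U_t(x,y_0)\dd x$.

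\begin{lemma}\label{lem:X}
The process $X$ is a supermartingale. If $f$ is non-decreasing and $0\le f''(z)\le(1+z)^{\theta-1}$, then
\[
\E[f(X_t)|\cF_r]\le f(X_r)+C(1+x_0^+)^C\int_r^t\Big(\frac{\ell^3}{t-s}\Big)^{1/2}V\,\E\big[(I+q)P_{t-s}Q_s(y_0)\,\big|\,\cF_r\big]\dd s.
\]
\end{lemma}

\begin{proof}
The function $e^{\mu x}k_s\chi$ solves $\partial_su=\cD u$ and vanishes at $b$. Hence
\[
(\cD+\cA-\partial_s)g_s=\frac{P_s(y,y_0)}{2N}e^{\mu b}(k_s\chi)'(b)\Ind_{(x>b)}.
\]
A site holds at most $N$ particles, so the sum of this over the particles is at most $\frac12e^{\mu b}(k_s\chi)'(b)=\partial_s\,e^{\mu b}\int\chi\beta_s$. Removals decrease $X$. This proves the first claim.

We have $X_r\ge g_{t-r}(x_i,y_i)$ for every particle $i$, and $f(z+g)-f(z)-f'(z)g\le g^{1+\theta}/\theta$. By It\^o's formula, the drift of $f(X)$ is therefore at most $C\la\eta,q(g^{1+\theta})+(\partial_xg)^2(1+g)^{\theta-1}\ra$. In view of \eqref{eq:P}, it remains to show that for $x\le c$,
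\begin{equation}\label{eq:g}
g_s^{1+\theta}+(\partial_xg_s)^2(1+g_s)^{\theta-1}\le C(1+x_0^+)^C\big(VP_s(y,y_0)\big)^{1+\theta}e^{p\mu\xi}.
\end{equation}
By \eqref{eq:ell} and Lemma \ref{lem:bm}(d), both $g_s$ and $\partial_xg_s$ are at most $C\ell^3VP_se^{\mu\xi}$. This gives \eqref{eq:g} if $x\le0.9\ell$, because $e^{\theta\mu\xi/2}$ then absorbs any power of $\ell$. It also gives \eqref{eq:g} if $x_0\ge\ell/2$, because $(1+x_0)^C$ then does so.

In the remaining case, split the integral defining $g_s$ at $0.7\ell$ and use Lemma \ref{lem:bm}(b) on the upper part. This yields $g_s\le C(1+x_0^+)VP_s(1+c-x)e^{\mu\xi}$. By Lemma \ref{lem:bm}(d), $k_s\chi$ is non-increasing on $[x-1,c]$, so that $\partial_xg_s\le Cg_s$. Thus \eqref{eq:g} holds here as well.
\end{proof}

\subsection{The left-most particle}

We use two initial conditions.
\begin{itemize}
\item[(P)] A continuous function $h_0$ on $\T^d=(\R/\Z)^d$ is given. Each site $y$ holds $N$ independent particles, drawn from the density proportional to $e^{-\mu x}\sin(\omega x)\Ind_{(0,\ell)}(x)$ and shifted by $h_0(y/M)$. The ceiling satisfies $A>\|h_0\|_\infty+1$.
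\item[(S)] There are $n$ particles at position $\ell-1$, at arbitrary sites, and $A=0$.
\end{itemize}

\begin{lemma}\label{lem:mom}
Let $x\ge0$. Under \textup{(P)}, uniformly in $t$ and $y$,
\begin{gather}
\E\sum_{i:\,y_i=y}e^{\mu\xi_i}\le\frac C{V\ell},\qquad \E Y_t\le\frac C\ell,\qquad \E Q_t(y)\le\frac C{V\ell^3},\label{eq:first}\\
\P(m_t(y)>x)\le C(1+x)^Ce^{-(1+\theta)\mu x}.\label{eq:tail}
\end{gather}
Under \textup{(S)}, the bound \eqref{eq:tail} holds on average over $y\in G$ and $t\in[0,\ell^3]$, with an extra factor $n^2$.
\end{lemma}

\begin{proof}
Take $b=0$. Since $\E X_t\le\E X_0$ for every $\chi$, we have for almost every $x\in(0,c)$,
\begin{equation}\label{eq:U}
e^{\mu x}\E U_t(x,y)\le\int k_t(x,x')e^{\mu x'}P_t\E U_0(x',y)\dd x'+\beta_t(x).
\end{equation}
Under (P), $e^{\mu x}\E U_0\le C\big((1+x)\wedge(c-x)\big)$. This bound is comparable to $c\sin(\pi x/c)+(c-x)/c$, the sum of an eigenfunction and a harmonic function. By Lemma \ref{lem:bm}(b),(e), the right side of \eqref{eq:U} obeys the same bound. Integration by parts and \eqref{eq:ell} give \eqref{eq:first}. We also get $\E X_0\le C(1+x_0)$.

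Now take $f(z)=\frac12(1+z)^{1+\theta}$. Up to a constant, $X_0$ is a sum of independent variables $\zeta_i\ge0$, and
\[
\E\Big(\sum\zeta_i\Big)^{1+\theta}\le C\Big(\sum\E\zeta_i\Big)^{1+\theta}+C\sum\E\zeta_i^{1+\theta}.
\]
By \eqref{eq:g}, \eqref{eq:first} and $V^\theta\le C\ell^{3/2}$, we get $\E f(X_0)\le C(1+x_0)^C$. Lemma \ref{lem:X} and \eqref{eq:first} give the same bound for $\E f(X_t)$. On the event $\{m_t(y_0)>x_0+1\}$ we have $X_t\ge e^{\mu x_0}$, and \eqref{eq:tail} follows.

Under (S), \eqref{eq:U} and Lemma \ref{lem:bm}(c),(e) give $\int_0^{\ell^3}\sum_ye^{\mu x}\E U_t(x,y)\dd t\le CnV\ell^3(c-x)$. Hence $\int_0^{\ell^3}\E Q_t\dd t\le Cn$. The average over $(t,y_0)$ of the integral term in Lemma \ref{lem:X} is then at most $Cn(1+x_0)^C$. By \eqref{eq:g} and \eqref{eq:P}, the average of $f(X_0)$ is at most $Cn^{1+\theta}(1+x_0)^C$. We conclude as before.
\end{proof}

\section{The speed}\label{sec:speed}

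\begin{theorem}\label{th:speed}
Let $G=\Z^d$, or let $G=\T_M^d$ with $M\le C_0\log^{3/2}N$. Define $\ell$ by \eqref{eq:ell}. There is a constant $C=C(d,C_0)$ such that for large $N$,
\[
\Big|v_N(G)-\sqrt{2-\pi^2/\ell^2}\Big|\le\frac C{\log^3N}.
\]
In particular, \eqref{eq:speed} holds.
\end{theorem}

\subsection{The upper bound}\label{sec:upper}

Let $\chi$ be smooth and non-decreasing, equal to $0$ on $(-\infty,3]$ and to $1$ on $[4,\infty)$. For $x\le\ell-1$ put $w(x)=10\chi(x)e^{\mu\xi}\omega^{-1}\sin\omega x$. This function is non-decreasing, and $w(\ell-2)>1$. Hence $\Psi=1-(1-w)_+^3$, extended by $1$ to the right, is non-decreasing and $C^2$. We have $\cD w=e^{-\mu\ell}\gamma_0$, where $\gamma_0$ is bounded and supported in $[3,4]$. Integration by parts gives
\begin{equation}\label{eq:gain}
\int e^{-x}\gamma_0(x)\dd x=5\int e^{(\mu-1)x}\chi'(x)\Big(\cos\omega x-(\mu-1)\frac{\sin\omega x}\omega\Big)\dd x\le-1.
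\end{equation}

On $\Z^d$, let $o$ range over $\Z^d$ and put $\varrho_o(y)=(1+|y-o|^2\ell^{-3})^{1/2}$. On the torus, let $o$ take a single value and put $\varrho_o=0$. The sum $\Sigma=\sum_oe^{-\varrho_o(y)}$ does not depend on $y$. Define
\[
\phi_{u,o}(x,y)=\Psi(x-u-\varrho_o(y)),\qquad F_{u,o}=\prod_i\big(1-\phi_{u,o}(x_i,y_i)\big),\qquad \cV=\sum_o\int_\R e^u(1-F_{u,o})\dd u.
\]
Since $\Psi=1$ on $[\ell,\infty)$, we have $\cV_t\ge\Sigma e^{R_t-\ell}$.

\begin{proposition}\label{prop:V}
For every finite initial configuration, $e^{-Ct/\ell^3}\cV_t$ is a supermartingale.
\end{proposition}

\begin{proof}
Fix $(u,o)$, and write $\bar x=x-u-\varrho_o(y)$. Let $F^{(i)}$ be the product without the factor $i$. Removals decrease $1-F$, so its drift is at most $\sum_iF^{(i)}\mathcal E(x_i,y_i)$, where
\[
\mathcal E=\tfrac12\partial_x^2\phi-\mu\partial_x\phi+(1-\phi)\,q\phi.
\]
Where $\phi=1$, we have $\mathcal E=0$. Elsewhere, the concavity of $1-(1-w)^3$ and the bound $\Psi\le3w$ give $\mathcal E\le3(1-w)^2(\cD+\cA)[w(\bar x)]$.

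The first and second differences of $\varrho_o$ are $O(\ell^{-3/2})$ and $O(\ell^{-3})$, respectively. Therefore $|\cA[w(\bar x)]|\le C\ell^{-3}\big(w(\bar x)+e^{-\mu\ell}\Ind_{[2,5]}(\bar x)\big)$. With \eqref{eq:gain} we obtain
\[
\mathcal E\le C\ell^{-3}\phi+e^{-\mu\ell}\gamma(\bar x),
\]
where $\gamma$ is bounded, is supported in $[2,5]$ and satisfies $\int e^{-x}\gamma\le-1$.

Next, $\sum_iF^{(i)}\phi(x_i,y_i)\le1-F$ and $F^{(i)}\gamma\le\gamma+C(1-F)\Ind_{[2,5]}$. We integrate over $u$ and sum over $o$. This is legitimate because all terms are dominated by a multiple of $\sum_ie^{x_i}$. The drift of $\cV$ is at most
\[
C\ell^{-3}\cV+e^{-\mu\ell}\sum_i\Big(-\Sigma e^{x_i}+C\sum_o\int e^u(1-F_{u,o})\Ind_{[2,5]}(\bar x_i)\dd u\Big).
\]
The terms with $\varrho_o(y_i)>K$ contribute at most $Ce^{x_i}\sum_{o:\,\varrho_o(y_i)>K}e^{-\varrho_o(y_i)}$. For a large constant $K$, this is less than $\Sigma e^{x_i}$. For each $o$, at most $CNV$ particles satisfy $\varrho_o(y_i)\le K$. The other terms thus contribute at most $Ce^{-\mu\ell}NV\cV\le C\ell^{-3}\cV$.
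\end{proof}

It follows that $\E e^{R_t}\le C_Ne^{Ct/\ell^3}$, and so $v_N(G)\le\mu+C\ell^{-3}$.

We note a second consequence. Since $\Psi(x)\le C\ell e^{\mu\xi}$, under (P) we have $\E\cV_0\le\int e^u(1\wedge Ce^{-\mu u})\dd u\le C$. The maximal inequality then gives, with $C$ independent of $A$ and $T$,
\begin{equation}\label{eq:tau}
\P(\tau_A\le T\ell^3)\le Ce^{CT-A}.
\end{equation}

\subsection{The lower bound}

By Lemma \ref{lem:mono}, $v_N(\Z^d)\ge v_N(\T_M^d)$ for $M=\lfloor\log^{3/2}N\rfloor$, and the two graphs have the same $\ell$. We may therefore assume that $G$ is a torus.

\begin{lemma}\label{lem:window}
There are constants $T_0\in(0,1)$ and $\delta>0$ with the following property. Let $1\le j\le\log^2\ell$, and let $I\subset[T_0\ell^3/2,T_0\ell^3]$ be an interval of length $T_0\ell^3/(10j^2)$. Starting from one particle at $0$,
\[
\P(R_t<-4j\text{ for all }t\in I)\le Ce^{-\delta j}.
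\]
\end{lemma}

\begin{proof}
Put $n=\lceil e^{\theta j/4}\rceil$. Without selection, the number of particles at time $j$ is geometric with mean $e^j$. Outside an event of probability $Ce^{-j/2}$, this number lies in $[n,N]$, so that no selection has occurred, and all positions exceed $-4j$. By Lemma \ref{lem:mono} and a translation, it suffices to show that under (S) the truncated system hits $\ell$ during $I-j$ with probability at least $1-Ce^{-\delta j}$.

Embed this system in the system without selection, by letting the particles removed by selection live on. In the latter system, let $\cN$ count the particles which first hit $\ell$ during $I-j$, without having hit $j$ before. Let $\cN'$ count those among them whose line of descent was removed by selection. We need $\cN>\cN'$.

By the many-to-one formula and Lemma \ref{lem:bm}(e), reflected, a particle at $x$ has on average at most
\[
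\bar n(x)=Ce^{\mu\xi}\big(x\wedge(1+\ell-x)\big)\Ind_{(x>j)}
\]
descendants counted in $\cN$. The sine series for the exit density of $(j,\ell)$ gives
\[
\E\cN\ge C^{-1}n\,|I|\,\ell^{-3}e^{-C_1jT_0},
\]
with an absolute constant $C_1$. We choose $T_0=\theta/(16C_1)$. By the many-to-two formula and Lemma \ref{lem:bm}(c) for $(0,\ell)$,
\[
\operatorname{Var}\cN\le n\bar n(\ell-1)+2n\int_0^{\ell^3}\!\!\int_0^\ell e^{\mu(\ell-1-x)}k_t(\ell-1,x)\bar n(x)^2\dd x\,\dd t\le Cn.
\]
Hence $\P(\cN=0)\le Cj^4e^{-\theta j/8}$. Finally, by $\hat m\le m$, \eqref{eq:ell} and Lemma \ref{lem:mom},
\[
\E\cN'\le CNe^{-\mu\ell}\sum_y\int_0^{\ell^3}\E\big[m_t(y)e^{\mu m_t(y)};\ m_t(y)>j\big]\dd t\le Cn^2e^{-\theta j}\le Ce^{-\theta j/2}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:speed}]
Place disjoint intervals $I_1<I_2<\dots<I_J$ as in Lemma \ref{lem:window}, with $J=\lfloor\log^2\ell\rfloor$. Let $\sigma$ be the first time $t$ such that $t\in I_j$ and $R_t\ge-4j$ for some $j$. If there is no such time, let $\sigma=T_0\ell^3$. Since $R$ dominates a Brownian motion with drift $-\mu$, the Cauchy--Schwarz inequality gives
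\[
\E R_\sigma^-\le C\sum_jje^{-\delta(j-1)}+C\ell^3e^{-\delta J/2}\le C.
\]
At time $\sigma$, keep only the right-most particle, and repeat. The cycles are i.i.d.\ and last at least $T_0\ell^3/2$. Lemma \ref{lem:mono} and the law of large numbers yield $v_N(G)\ge\mu-C\ell^{-3}$.
\end{proof}

\section{Local equilibrium}\label{sec:local}

For the rest of the paper, $G=\T_M^d$ with $M/\log^{3/2}N\to\lambda\in(0,\infty)$, and the initial condition is (P). \emph{Time is now measured in units of}
\[
t_N=\frac{\log^3N}{2\pi^2}\sim\frac{\sqrt2\,\ell^3}{\pi^2},
\]
and ranges over a fixed interval $[0,T]$. We identify a site $y$ with $y/M\in\T^d$, and functions on $G$ with step functions on $\T^d$. Let $D=\lim t_N/(2dM^2)$. We write $S_t$ for the semigroup generated by $D\Delta$ on $\T^d$, and also for its kernel. In this section we work with the truncated system.

To record the genealogy, we give the particles \emph{colours}, which are inherited at birth and do not affect the dynamics. At first there is one colour. Fix a finite smooth partition of unity $(\varpi_j)$ on $\T^d$ and finitely many \emph{labelling times} in $[0,T)$. At each of these times, the colour $a$ of a particle at $y$ is replaced by $(a,j)$, where the label $j$ is drawn independently with probability $\varpi_j(y)$. Define
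\[
W(x)=\frac{\pi e^{\mu x}\sin\omega x}{NV\ell^2}\Ind_{(0,\ell)}(x),\qquad Z^a_t=\sum_{i\text{ of colour }a}W(x_i)\delta_{y_i},\qquad \mathbf Z=(Z^a)_a,\qquad Z=\sum_aZ^a.
\]
Put $\nu=e^{\mu m}$ and $\hat\nu=e^{\mu\hat m}\le\nu$. Let $\hat\nu^a$ be $\hat\nu$ times the indicator that the removed particle has colour $a$. By Lemma \ref{lem:mom}, for every $p'<1+\theta$,
\begin{equation}\label{eq:UI}
\E Z_t(\{y\})\le C/V,\qquad \E\,\nu_t(y)^{p'}\le C.
\end{equation}
We write $O^*$ for a term bounded by $C(e^{\mu\xi}+e^{-\mu\ell})$. The sum of such a term over the particles is $O(Y)$, which tends to $0$ in $L^1$.

\begin{lemma}\label{lem:lin}
Let $\psi$ be smooth, and let $r<t$ with no labelling time in $(r,t]$. Then
\begin{gather}
\E|\la Z^a_t-Z^a_r,\psi\ra|\le C\|\psi\|_{C^2}\sqrt{t-r}+o(1),\label{eq:cont}\\
\E\Big|\int_r^t\Big(\int\hat\nu^a_s\psi\,\dd y-\la Z^a_s,\psi\ra\Big)\dd s\Big|=o(1).\label{eq:flux}
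\end{gather}
The same holds for $Z$ and $\hat\nu$ and all $r<t$. Moreover, $\E\max_k\la Z_{t_k},1\ra\le C+o(1)$ for every finite set of times $t_k$.
\end{lemma}

\begin{proof}
The functions
\[
w_1=\frac{\pi e^{\mu x}}{NV\ell^2}\sin\frac{\pi x}c,\qquad w_2=\frac{e^{\mu x}}{NVt_N}\Big(1-\frac xc\Big)\cos\frac{\pi x}c
\]
vanish at the ceiling. A direct computation gives, for $x\le c$,
\begin{gather*}
w_1=W+O^*,\qquad t_N\cD w_1=O(W)+O^*,\qquad w_2=O^*,\qquad t_N\cD w_2=W+O^*,\\
w_1^2+(w_1')^2+\ell^2\big(w_2^2+(w_2')^2\big)\le Ce^{p\mu\xi}.
\end{gather*}
We apply \eqref{eq:ito} to $w_k(x)\psi(y)$, restricted to colour $a$, and note that $t_N\cA\psi=O(\|\psi\|_{C^2})$.

For $w_1$, the drift and the derivative of the bracket are bounded in $L^1$, by \eqref{eq:first}. The expected variation of $\mathcal K$ per unit time is at most $C\sup\E[|\hat m|\hat\nu]\le C$. This gives \eqref{eq:cont} and, with Doob's inequality, the maximal bound.

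For $w_2$, the boundary terms and the martingale tend to $0$ in $L^1$, and the drift is $\la Z^a,\psi\ra+O(Y)$. By \eqref{eq:tail}, the compensator of $\mathcal K$ is $\iint\hat\nu^a\psi+o(1)$ in $L^1$. The bracket of the compensated sum has expectation at most $C\sup\E[(1+\hat m^2)\hat\nu^2]/(NVt_N)$. This tends to $0$, by \eqref{eq:UI} and $\hat\nu\le CNVt_N$. Thus \eqref{eq:flux} holds.
\end{proof}

The next lemma needs a sharp constant. It uses the fact that the profile $(1+\mu x)e^{-\mu x}$ is tangent to $1$ at the origin.

\begin{lemma}\label{lem:sharp}
For $\ep\in(0,1/2)$,
\[
\lim_{h\to0}\limsup_{N\to\infty}\ \sup_{y_0,\ h^2\le t-r\le h}\P\big(\nu_t(y_0)>(1+\ep)(S_{t-r}Z_r(y_0)+\ep)\big)=0.
\]
\end{lemma}

\begin{proof}
Put $\zeta=S_{t-r}Z_r(y_0)$. Since $\E\zeta\le C$, we may restrict to the event $\{\zeta\le K\}$. Conditionally on $\cF_r$, we use Lemma \ref{lem:X} with $e^{\mu b}=\zeta+\ep$ and $x_0=b$. We let $\chi(b+\cdot)$ be a fixed density on $(\ep/4,\ep/2)$, with mean $\bar x$. By Lemma \ref{lem:bm}(a), with $s=(t-r)t_N$,
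\[
g_s(x,y)\le(1+Ch)\,\mu\bar x\,VP_s(y,y_0)\big(W(x)+Ce^{\mu\xi}\big).
\]
The local central limit theorem, \eqref{eq:first} and Lemma \ref{lem:bm}(e) now give
\[
X_r\le(1+Ch)e^{\mu b}(1+\mu\bar x)+o(1)\qquad\text{in probability}.
\]
For small $h$, the probability that $X_r$ exceeds $z_1=e^{\mu b}(1+\mu\bar x+\bar x^2/4)$ therefore tends to $0$. On the other hand, if $m_t(y_0)>b+\ep/2$, then Jensen's inequality gives
\[
X_t\ge e^{\mu(b+\bar x)}\ge z_2=e^{\mu b}(1+\mu\bar x+\bar x^2/2).
\]
Choose $f$ in Lemma \ref{lem:X} to vanish on $[0,z_1]$, with $f(z_2)$ bounded below in terms of $\ep$ and $K$. By \eqref{eq:first}, the integral term has expectation $O(\sqrt h)$. Hence $\P(m_t(y_0)>b+\ep/2,\ \zeta\le K)\le C\sqrt h+o(1)$.
\end{proof}

\begin{proposition}\label{prop:local}
For $t\in(kh,(k+1)h]$ put $\zeta^h_t=S_{t-kh}Z_{kh}$. Then
\[
\lim_{h\to0}\limsup_{N\to\infty}\E\int_0^T\!\!\int_{\T^d}\big(|\nu-\zeta^h|+|\hat\nu-\zeta^h|\big)\dd y\,\dd t=0.
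\]
\end{proposition}

\begin{proof}
In this double limit, Lemma \ref{lem:sharp} and \eqref{eq:UI} give $\E\iint(\nu-\zeta^h)_+\to0$. Lemma \ref{lem:lin} gives $\E\iint(\hat\nu-\zeta^h)\to0$. Since $\hat\nu\le\nu$, the claim follows.
\end{proof}

\section{The genealogy}\label{sec:gen}

Let $\Xi$ be a Poisson process on $(0,T)\times\T^d\times(0,\infty)$ with intensity $\dd s\,\dd y\,\rho^{-2}\dd\rho$. We call its points \emph{atoms}. Put $\cZ_0=e^{\sqrt2h_0}$ and $c_\ep=c_*+\log\ep$, where $c_*$ is the absolute constant defined in Section \ref{sec:mp}. Only finitely many atoms have weight $\rho>\ep$. Hence the equation
\begin{equation}\label{eq:Z}
\cZ^\ep(t,y)=e^{c_\ep t}S_t\cZ_0(y)+\sum_{(s,y',\rho)\in\Xi:\ s<t,\ \rho>\ep}e^{c_\ep(t-s)}S_{t-s}(y-y')\,\rho\,\cZ^\ep(s,y')
\end{equation}
defines $\cZ^\ep$ by induction over the atoms.

A \emph{lineage} at $(t,y)$ moves backwards in time as follows. It picks a term on the right of \eqref{eq:Z} with probability proportional to its size. If it picks an atom, it follows a Brownian bridge with generator $D\Delta$ to $(s,y')$ and starts afresh from there. If it picks the first term, it follows a bridge to $(0,y')$, where $y'$ has density proportional to $S_t(y-y')\cZ_0(y')$. Thus a lineage is a directed polymer path, and its law does not depend on $c_*$.

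Start $n$ lineages at time $T$ from independent uniform points. Given $\Xi$, let them move independently, except that lineages which reach the same atom merge and continue as one. Let $\Gamma^\ep_s$ record their locations at time $s$, together with the partition of $\{1,\dots,n\}$ into merged lineages.

In the $N$-BBM, sample $n$ particles uniformly at time $T$. Let $\Gamma^N_s$ record the rescaled sites of their ancestors at time $s$, together with the partition according to common ancestors at that time.

\begin{theorem}\label{th:gen}
Suppose that $M/\log^{3/2}N\to\lambda\in(0,\infty)$ and that the initial condition is \textup{(P)}. As $\ep\to0$, the pair $(\Gamma^\ep,\cZ^\ep)$ converges in law to a pair $(\Gamma,\cZ)$. As $N\to\infty$,
\[
\big(\Gamma^N,\ e^{\sqrt2m}\big)\longrightarrow(\Gamma,\cZ)\qquad\text{in law}.
\]
The first components converge in the sense of finite-dimensional distributions, and the second ones in $L^1([0,T]\times\T^d)$.
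\end{theorem}

\subsection{The environment}

Let $\cZ^{\ep,B}$ be defined by \eqref{eq:Z} after deleting the atoms of weight larger than $B$. The following facts are essentially known \cite{SLB,BL}. We include a proof for the torus.

\begin{lemma}\label{lem:she}
We have $\sup_{\ep<B,\,t,\,y}\E\,\cZ^{\ep,B}(t,y)^{1+\theta}<\infty$. As $\ep\to0$, $\cZ^\ep$ converges in probability to a field $\cZ$, both in $L^1([0,T]\times\T^d)$ and in $L^1(\T^d)$ at each time. For every $(t,y)$, $\cZ(t,y)>0$ almost surely. Finally, $\|\cZ_T-S_h\cZ_{T-h}\|_{L^1}\to0$ in probability as $h\to0$.
\end{lemma}

\begin{proof}
With $\widetilde\Xi$ the compensated process, $\cZ^{\ep,B}$ solves
\[
\cZ_t=S_t\cZ_0+(c_*+\log B)\int_0^tS_{t-s}\cZ_s\dd s+\int_{s<t,\ \ep<\rho\le B}S_{t-s}(\cdot-y')\,\rho\,\cZ(s,y')\,\dd\widetilde\Xi.
\]
By the Burkholder inequality, the moment of order $1+\theta$ of an integral against $\widetilde\Xi$ is at most $C$ times the integral of that moment of the integrand. Moreover, $\int S_s^{1+\theta}\dd y\le Cs^{-1/2}$ and $\int_0^\ep\rho^{\theta-1}\dd\rho=\ep^\theta/\theta$. Picard iteration gives the moment bound. Gronwall's lemma gives $\E|\cZ^{\ep,B}-\cZ^{\ep',B}|^{1+\theta}\le C_B\ep^\theta$ for $\ep'<\ep$, uniformly in $(t,y)$. The limit $\cZ^{0,B}$ satisfies $\E|\cZ^{0,B}_T-S_h\cZ^{0,B}_{T-h}|^{1+\theta}\le C_B\sqrt h$. Since $\cZ^\ep=\cZ^{\ep,B}$ for all $\ep$ outside an event of probability at most $T/B$, both convergence statements follow.

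For positivity, note that $\cZ\ge\cZ^{0,B}$ for every $B>0$. By the same estimates, $B^{-t}\cZ^{0,B}(t,y)$ converges in probability to $e^{c_*t}S_t\cZ_0(y)>0$ as $B\to0$.
\end{proof}

\subsection{The martingale problem}\label{sec:mp}

Let $\Phi_*$ be the increasing solution of $\frac12\Phi_*''-\sqrt2\Phi_*'+\Phi_*-\Phi_*^2=0$ with limits $0$ and $1$. It is classical \cite{Bra} that $f_*(\xi)=e^{-\sqrt2\xi}\Phi_*(\xi)$ is asymptotic to a positive multiple of $|\xi|$ as $\xi\to-\infty$. Since $f_*''=2e^{\sqrt2\xi}f_*^2$, we can translate $\Phi_*$ so that $f_*(\xi)=-\alpha\xi+\mathsf r(\xi)$. Here $\alpha>0$, $\mathsf r\ge0$, and $\mathsf r$ and its first three derivatives are $O(\xi^2e^{\sqrt2\xi})$ at $-\infty$. With $\gamma_E$ denoting Euler's constant, we set
\[
\kappa=\frac\alpha{2\sqrt2\,\pi^2},\qquad c_*=\gamma_E-1+\log\kappa.
\]

Let $\bz=(z^a)$ be a family of densities on $\T^d$, and put $z=\sum_az^a$. For a functional $F$ with gradient $\nabla F(y,a)$, define
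\begin{align*}
J_{y,\rho}F(\bz)&=\sum_a\frac{z^a(y)}{z(y)}F\big(\bz+\rho z(y)\delta_{(y,a)}\big)\qquad(J_{y,\rho}F=F\text{ if }z(y)=0),\\
\cL F(\bz)&=\la\bz,(D\Delta+c_*)\nabla F\ra+\int\dd y\int_0^\infty\Big(J_{y,\rho}F-F-\rho\Ind_{(\rho\le1)}\sum_az^a(y)\nabla F(y,a)\Big)\frac{\dd\rho}{\rho^2}.
\end{align*}
Recall that $\int_0^\infty(e^{-\rho u}-1+\rho u\Ind_{(\rho\le1)})\rho^{-2}\dd\rho=u\log u+(\gamma_E-1)u$. For smooth $\psi^a>0$ and $F(\bz)=\exp(-\sum_a\la z^a,\psi^a\ra)$, this gives
\begin{equation}\label{eq:L}
\cL F=F\sum_a\int z^a\Big(\psi^a\log\frac{z\psi^a}\kappa-D\Delta\psi^a\Big)\dd y.
\end{equation}

\begin{proposition}\label{prop:mp}
Every subsequence has a further subsequence along which $(\mathbf Z,\nu)$, for the untruncated system, converges in law to a pair $(\bz,z)$. The convergence is in finite-dimensional distributions and in $L^1$, respectively. The limit has the following properties.
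\begin{enumerate}
\item The process $\bz$ is c\`adl\`ag, and $\sum_az^a_t$ has density $z(t,\cdot)$ for almost every $t$. Almost surely, $\iint z^p<\infty$.
\item The initial density is $\cZ_0$. At a labelling time, $z^a$ is replaced by $(\varpi_jz^a)_j$.
\item Between labelling times, $F(\bz_t)-\int^t\cL F(\bz_s)\dd s$ is a martingale for every $F$ as in \eqref{eq:L}.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Limit points.} By \eqref{eq:tau}, the convergence statements of Section \ref{sec:local} hold in probability for the untruncated system. Let $\iota^a_t(y)\in[0,1]$ be the probability that a removal at $(t,y)$ concerns colour $a$. Choose a subsequence along which the following converge jointly in law: $\mathbf Z$ at rational times and on both sides of the labelling times, the times $\tau_A\wedge2T$ for integer $A$, and the functions $\iota^a$ in the weak-$*$ topology.

By \eqref{eq:cont}, the limit extends to a process $\bz$ which is stochastically continuous between labelling times. The convergence then holds at all times, and in measure on $[0,T]$. Each $\zeta^h$ is a continuous function of finitely many $Z_t$. Proposition \ref{prop:local} therefore shows that $\nu$ converges jointly in $L^1$, and that its limit $z$ is the density of $\sum_az^a_t$. Fatou's lemma and \eqref{eq:UI} give $\iint z^p<\infty$. By Proposition \ref{prop:local} and \eqref{eq:flux}, the limit of $\iota^a$ satisfies $\iota^az=z^a$.

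Property 2 follows by computing means, because the variances are at most $C\,\E\sum_iW(x_i)^2\le C\,\E Q\to0$.

\emph{A test function.} Put $\Phi(x)=e^{\mu\xi}\big(\alpha\omega^{-1}\sin\omega x+\mathsf r(\xi)\big)$, and recall that $\sin\omega x=-\sin\omega\xi$. For $\xi$ bounded above, $\Phi(x)-\Phi_*(\xi)\to0$ uniformly. Also
\begin{equation}\label{eq:res}
\cD\Phi-\Phi^2=e^{\mu\xi}\Big(\tfrac{\omega^2}2\mathsf r+e^{\sqrt2\xi}f_*^2-e^{\mu\xi}\big(\alpha\omega^{-1}\sin\omega x+\mathsf r\big)^2\Big)=O(\ell^{-2}e^{p\mu\xi}).
\end{equation}
Let $\kappa_N=\alpha\pi^{-2}NV\ell^3e^{-\mu\ell}$, which tends to $\kappa$. Define
\[
\phi(x,y,a)=\Phi\Big(x+\frac1\mu\log\frac{\psi^a(y)}{\kappa_N}\Big),\qquad \widetilde F=\prod_i\big(1-\phi(x_i,y_i,a_i)\big).
\]
For $x\le c$ we have $-Ce^{-\mu\ell}\le\phi\le1-C^{-1}$. We also have $\phi^2=O^*$ and $\partial_x^k\phi=\mu^k\psi^aW+O^*$ for $0\le k\le3$. Taylor's formula gives
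\begin{equation}\label{eq:Aphi}
t_N\cA\phi=(D\Delta\psi^a+o(1))W+O^*.
\end{equation}
Up to time $\tau_A$, it follows that $\widetilde F\le2$ and $|\log\widetilde F-\log F(\mathbf Z)|\le CY$. Treating separately the cases where $CY$ is smaller or larger than $-\frac12\log F(\mathbf Z)$, we deduce
\begin{equation}\label{eq:FF}
(1+\la Z,1\ra)\,|\widetilde F-F(\mathbf Z)|\le CY.
\end{equation}

\emph{The drift.} Before $\tau_A$, the drift of $\widetilde F$ is exactly
\[
t_N\widetilde F\Big[-\sum_i\Big(\frac{\cD\phi-\phi^2}{1-\phi}+\cA\phi\Big)(x_i,y_i,a_i)+N\sum_y\hat\phi\,\frac{1-\phi_{\rm child}}{1-\hat\phi}\Big].
\]
Here $\phi_{\rm child}$ and $\hat\phi$ are the values of $\phi$ at the newborn and at the removed particle, and the last term is averaged over the parent. By \eqref{eq:res} and \eqref{eq:Aphi}, $t_N$ times the sum over $i$ equals $\sum_a\la Z^a,D\Delta\psi^a\ra+o(1)$ in $L^1$.

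In the sum over $y$, the fraction is bounded. It tends to $1$ unless the parent lies to the right of $\ell/2$, an event whose probability tends to $0$ by \eqref{eq:first}. Furthermore, $t_NNV|\phi|\le C(1+|x|)e^{\mu x}$. Uniformly for $x$ bounded above,
\[
t_NNV\phi(x,y,a)=e^{\mu x}\psi^a\log\frac{e^{\mu x}\psi^a}\kappa+o(1).
\]
By \eqref{eq:UI}, Proposition \ref{prop:local} and \eqref{eq:FF}, the drift of $\widetilde F$ is therefore
\[
F(\mathbf Z)\sum_a\Big(\int\iota^a\nu\psi^a\log\frac{\nu\psi^a}\kappa\,\dd y-\la Z^a,D\Delta\psi^a\ra\Big),
\]
up to an error which tends to $0$ in $L^1(\Ind_{(t<\tau_A)}\dd t\,\dd\P)$. This expression is uniformly integrable for that measure. Since $\nu$ converges strongly, the weak-$*$ convergence of $\iota^a$ is enough to pass to the limit.

Let $\Theta\ge0$ be a bounded continuous function of finitely many values of $\bz$ up to time $r$. We obtain
\[
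\Big|\E\Big[\Theta\Big(F(\bz_t)-F(\bz_r)-\int_r^t\Ind_{(s<\tau_A)}\cL F(\bz_s)\dd s\Big)\Big]\Big|\le C\|\Theta\|_\infty e^{-A},
\]
where $C$ does not depend on $A$. By \eqref{eq:L}, $\cL F$ is bounded from below. Letting $A\to\infty$, monotone convergence gives Property 3. Regularising these martingales for countably many $F$, and using the maximal bound of Lemma \ref{lem:lin}, gives a c\`adl\`ag version.
\end{proof}

\subsection{Identification of the limit}

Define a coloured version $\bz^{\ep,B}$ of $\cZ^{\ep,B}$ as follows. Between atoms, each component solves $\partial_tz^a=(D\Delta+c_\ep)z^a$. At an atom $(s,y,\rho)$ with $\ep<\rho\le B$, a colour $a$ is drawn with probability $z^a(y)/z(y)$, and $\rho z(y)\delta_y$ is added to $z^a$. Labelling acts as in Proposition \ref{prop:mp}. We omit $B$ when it is infinite.

\begin{proposition}\label{prop:id}
Let $\bz$ be a limit point as in Proposition \ref{prop:mp}, and let $t_1,\dots,t_k\le T$. As $\ep\to0$, the vector $(\bz^\ep_T,\cZ^\ep_{t_1},\dots,\cZ^\ep_{t_k})$ converges in law to $(\bz_T,z_{t_1},\dots,z_{t_k})$, for the weak topology of measures.
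\end{proposition}

\begin{proof}
\emph{A class of functionals.} Fix $n\ge0$. Let $\psi>0$ be smooth on $\T^d$. Let $\chi$ be a finite sum of $n$-fold tensor products of smooth functions of $(y,a)$, with $|\chi|\le\psi^{\otimes n}$. Put
\[
F_{\psi,\chi}(\bz)=e^{-\la z,\psi\ra}\la\bz^{\otimes n},\chi\ra.
\]
Expanding the tensor power shows that
\begin{equation}\label{eq:der}
|\partial_\rho^jF_{\psi,\chi}(\bz+\rho\delta_{(y,a)})|\le C_n\psi(y)^j,\qquad j=0,1,2.
\end{equation}
Let $\sigma_K$ be the first time at which $\int_0^t\!\int z^p\ge K$. Stop the martingales of Proposition \ref{prop:mp} at $\sigma_K$, and differentiate them $n$ times with respect to $(\psi^a)$ at $\psi^a\equiv\psi$. This shows that the stopped martingale property holds for $F_{\psi,\chi}$. It extends in the usual way to functionals of this class which are $C^1$ in time \cite[Lemma 4.3.4]{EK}.

The class is preserved by the heat flow, by labelling and by multiplication with $e^{-\la z,\psi'\ra}$ for $\psi'\ge0$. It is also preserved by $J_{y,\rho}$, if we allow $\psi$ and $\chi$ to be measures. Indeed, $J_{y,\rho}$ replaces $\psi$ by $\psi+\rho\psi(y)\delta_y$. For each non-empty $I\subset\{1,\dots,n\}$, it adds to $\chi$ the term
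\[
\rho^{|I|}\prod_{i\in I}\delta_y(y_i)\ \times\ \big(\chi\text{ with the arguments in $I$ set to }(y,a_{\min I})\big).
\]
These operations preserve the bound $|\chi|\le\psi^{\otimes n}$.

\emph{The dual.} Fix $F_{\psi,\chi}$ and smooth $\psi_1,\dots,\psi_k\ge0$. Take $\Xi$ independent of $\bz$. Let $F_s(\bz')$ be the conditional expectation of
\[
F_{\psi,\chi}(\bz^{\ep,B}_T)\prod_{j:\,t_j>s}e^{-\la z^{\ep,B}_{t_j},\psi_j\ra}
\]
given $\Xi$, when $\bz^{\ep,B}$ is started from $\bz'$ at time $s$. Then $F_s=F_{\psi_s,\chi_s}$ belongs to our class and depends only on the atoms after $s$. At an atom we have $F_{s-}=J_{y,\rho}F_s$. The function $\psi_s$ is a finite sum of solutions of the time-reversed equation \eqref{eq:Z}. Hence, by Lemma \ref{lem:she}, $\E\psi_s(y)^p\le C_B$ uniformly in $\ep$, $s$ and $y$.

Put $F^\delta_s=F_s\circ S_\delta$ and $\Theta_s=\prod_{t_j\le s}e^{-\la z_{t_j},\psi_j\ra}$. We follow the bounded process $\Theta_sF^\delta_s(\bz_s)$ up to time $T\wedge\sigma_K$. Given $\Xi$, we apply the martingale property between the atoms. We then average the jumps at the atoms by the Mecke formula. The operator $S_\delta$ commutes with the heat flow and with scalar multiplication. Hence $\partial_sF_s^\delta$ cancels the heat term of $\cL$, the term $c_*$, and the compensator of the weights in $(\ep,1]$.

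The remaining drift is $\Theta_s$ times the sum of the following three terms.
\begin{enumerate}
\item The part of $\cL F_s^\delta$ with $\rho\le\ep$. By \eqref{eq:der}, it is at most $C\ep^{\theta/2}\int(z\,S_\delta\psi_s)^p\dd y$ in absolute value. Its expected time integral is at most $C_BK\ep^{\theta/2}$.
\item The part with $\rho>B$, which is $O(1/B)$.
\item The term
\[
\int\dd y\int_\ep^B\big[J_{y,\rho}F_s^\delta(\bz_s)-(J_{y,\rho}F_s)(S_\delta\bz_s)\big]\rho^{-2}\dd\rho.
\]
The bracket is bounded. For almost every $s$, the functions $\psi_s$ and $\chi_s$ are continuous, and $S_\delta z_s^a\to z_s^a$ almost everywhere as $\delta\to0$. The expected time integral therefore tends to $0$ as $\delta\to0$.
\end{enumerate}
The jumps at the times $t_j$ and at the labelling times are bounded, and they also vanish as $\delta\to0$. Letting $\delta\to0$, we get
\[
\big|\E[\Theta_TF_{\psi,\chi}(\bz_T)]-\E[\Theta_0F_0(\bz_0)]\big|\le C\,\P(\sigma_K<T)+C_BK\ep^{\theta/2}+C/B.
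\]
The second expectation is the first one with $\bz$ replaced by $\bz^{\ep,B}$. Now let $\ep\to0$, and then $K,B\to\infty$.

The laws of the vectors in the statement are tight by Lemma \ref{lem:she}. Our functionals are bounded and continuous. They determine a law, because their expectations are the Taylor coefficients of its Laplace functional. This proves the proposition.
\end{proof}

In particular, $(z_t)$ has the law of $(\cZ_t)$. Hence $z_T$ has an almost everywhere positive density, and each $z^a_T$ has a density.

\subsection{Proof of Theorem \ref{th:gen}}

The measures $Z^a$ weight particles far ahead of the bulk, whereas the sample is uniform. The following lemma relates the two. Put $\cU^a=(NV)^{-1}\sum\delta_{y_i}$, where the sum is over the particles of colour $a$ at time $T$.

\begin{lemma}\label{lem:sample}
Jointly with the convergence in Proposition \ref{prop:mp}, $\cU^a$ converges to $(z^a_T/z_T)\,\dd y$.
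\end{lemma}

\begin{proof}
Pass to a subsequence along which the $\cU^a$ converge jointly with $\mathbf Z$. Their limits add up to Lebesgue measure, so it suffices to prove a lower bound. By \eqref{eq:tau} we may use the truncated system.

Fix $\ep,h,K$ and a smooth $\psi\ge0$. Put $\zeta=S_hZ_{T-h}$ and $\varphi=\psi\,\vartheta(\zeta)$, where $\vartheta$ is smooth and $\Ind_{[0,K]}\le\vartheta\le\Ind_{[0,2K]}$. For a site $y_0$, define $b=b(y_0)$ by $e^{\mu b}=(1+\ep)(\zeta(y_0)+2\ep)$. Choose a smooth $\chi\le1$ with compact support in $(0,\infty)$, such that $\chi\ge0$ and $2\int xe^{-\sqrt2x}\chi(x)\dd x\ge1-\ep$. With the kernel of $(b,c)$, put
\[
g^{y_0}_u(x)=e^{\mu x}\int k_u(x,x')e^{-\mu x'}\chi(x'-b)\dd x'\quad\text{for }x>b,\qquad g^{y_0}_u(x)=0\quad\text{for }x\le b.
\]
For $s\in[T-\ell^{-1/2},T]$ and $u=(T-s)t_N$, define
\[
\bar X_s=\frac1{NV}\sum_{y_0}\varphi(y_0)\sum_{i\text{ of colour }a}P_u(y_i,y_0)\,g_u^{y_0}(x_i).
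\]
Then $\bar X_T\le\la\cU^a,\psi\ra$. By Lemma \ref{lem:bm}(a), \eqref{eq:first} and \eqref{eq:cont}, the initial value of $\bar X$ is at least $(1-\ep)\la Z^a_T,\varphi e^{-\mu b}\ra-o(1)$ in probability.

We now apply \eqref{eq:ito}. Apart from selection, the drift is non-negative, because $g_u^{y_0}$ solves $\partial_ug=\cD g$, has a convex kink at $b$ and vanishes at $c$. By Lemma \ref{lem:bm}(b),(d), the bracket is at most $Ct_N\int Q_s\dd s$. Its expectation is $O(\ell^{-1/2})$.

By Lemma \ref{lem:bm}(c),(d),
\[
g^{y_0}_u(x)\le C(1+|x|)e^{\mu x}\big((1+u)^{-3/2}+\ell^{-3}\big)\Ind_{(x>b)}.
\]
The factor depending on $u$ has a bounded integral. The expected loss through selection is therefore at most
\[
C\sup\E\big[(1+|m_s(y)|)\,\nu_s(y);\ m_s(y)>b(y_0)\big]+o(1).
\]
The supremum is over our time window and over pairs of sites with $|y-y_0|\le M\ell^{-1/8}$. By Lemma \ref{lem:sharp} and \eqref{eq:UI}, it tends to $0$ as $N\to\infty$ and then $h\to0$.

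By Lemma \ref{lem:she}, $S_hz_{T-h}\to z_T$ in $L^1$, in probability. Hence the limit of $\la\cU^a,\psi\ra$ is almost surely at least
\[
\frac{1-\ep}{1+\ep}\int\psi\,\vartheta(z_T)\frac{z^a_T}{z_T+2\ep}\,\dd y.
\]
Let $\ep\to0$ and $K\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:gen}]
Fix finitely many times in $[0,T)$ and use them as labelling times. The colour of a sampled particle is the list of the labels received by its ancestors. In the same way, give the lineages of $\Gamma^\ep$ labels at these times: each block receives one independent label, drawn according to $\varpi_j$ at its location.

By \eqref{eq:Z} and induction over the atoms, the resulting colours can be generated as follows. Run $\bz^\ep$, and give the lineage started at $y$ the colour $a$ with probability $z^{\ep,a}_T(y)/\cZ^\ep_T(y)$, independently for the $n$ lineages. Indeed, the colour drawn at an atom is the colour of the single lineage which leaves that atom backwards in time.

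By Proposition \ref{prop:id}, $\bz^\ep_T$ converges in law to $\bz_T$. By Lemma \ref{lem:she}, the total densities converge in $L^1$ to a positive limit. The ratios $z^{\ep,a}_T/\cZ^\ep_T$ are bounded, so they converge in the weak-$*$ sense to $z^a_T/z_T$.

Together with Lemma \ref{lem:sample}, this shows that the locations at time $T$ and the colours of the $n$ individuals have the same limit law in the two models. This holds jointly with the fields $\cZ^\ep$ and $\nu$, by Propositions \ref{prop:mp} and \ref{prop:id}. By \eqref{eq:tail} and \eqref{eq:tau}, $\nu$ may be replaced by $e^{\sqrt2m}$.

Finally, choose the partition of unity so that all the $\varpi_j$ are at most $\delta$ and have supports of diameter at most $\delta$. A label then locates an ancestor up to distance $\delta$. Two distinct ancestors receive the same label with probability at most $\delta$. The state space of $\Gamma$ is compact and $\delta$ is arbitrary. Hence every limit point of $(\Gamma^N,e^{\sqrt2m})$ agrees with every limit point of $(\Gamma^\ep,\cZ^\ep)$. Both families therefore converge, and their limits are equal.
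\end{proof}

\end{document}
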